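# Counting four-edge-colorings of the square lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $L\times L$ square grid has $(\Gamma(1/4)^2/\sqrt{2\pi^3}+o(1))^{L^2}$ proper edge colorings with four colors. More generally, we compute the free energy of the fully packed double loop model for every loop weight $n\ge2$, confirming Bethe ansatz predictions of Dei Cont and Nienhuis. For every $n>2$ we also construct four distinct periodic Gibbs measures and compute their order parameter. The proofs use neither the Bethe ansatz nor correlation inequalities. They rest on an action of the affine Weyl group of $\mathfrak{sl}_4$ on local probabilities, obtained by reversing two-colored loops.

## 1. Introduction

A proper four-edge-coloring of the square lattice assigns colors $1,2,3,4$ to the edges so that all four colors meet at each vertex. Calling colors $1,2$ black and colors $3,4$ grey covers the lattice by two families of loops. Giving each loop a weight $n$ defines the *fully packed double loop model* $\mathrm{FPL}^2$ [KH, JK], and $n=2$ recovers uniformly random colorings.

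Dei Cont and Nienhuis [DN] derived the free energy of this model by the Bethe ansatz. Their derivation assumes, with numerical support, that the leading eigenvalue comes from real, closely packed Bethe roots with a limiting density. Two features make the model harder than the six-vertex model, where such predictions have been proved.

- First, the Bethe equations are nested, with three interacting families of roots.
- Second, the height function takes values in a three-dimensional lattice, and no FKG inequality is known for it.

This suggests a different question:

> *Can the number of colorings be computed directly from their two-colored loops?*

We show that it can. A coloring carries four families of directed curves, called *strands*, formed by the color pairs $12$, $23$, $34$ and $41$. Write $n=2\cosh\lambda$. For $\lambda>0$, one local weight biases all four families toward the counterclockwise direction. Reversing the strands around a face then reflects its height in a wall of an affine alcove. These reflections determine enough local probabilities to give the free energy per vertex,
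$$
f(\lambda)=\frac\lambda2+\log\prod_{j\ge0}\frac{(1-t^{4j+2})(1-t^{4j+3})}{(1-t^{4j+1})(1-t^{4j+4})},\qquad t=e^{-2\lambda}. \tag{1}
$$
Letting $\lambda\to0$ counts the colorings.

### Main results

Our main construction is an infinite-volume measure in which every strand is finite (Theorem 12) and the four reflection identities hold exactly (Theorem 13). We give three applications.

1. **Plaquette order** (Theorem 14): for every $n>2$ the model has four distinct periodic Gibbs measures, with order parameter $\coth\lambda\prod_{m\ge1}\tanh(m\lambda)\tanh(2m\lambda)$.
2. **Free energy** (Theorem 17): formula (1) holds for every $n>2$.
3. **Entropy of colorings** (Corollary 18): the number of colorings per vertex is $\Gamma(1/4)^2/\sqrt{2\pi^3}=1.66925\ldots$, on both grids and even tori.

The values in 2 and 3 are those predicted in [DN]. To our knowledge, none of the three statements had been proved before.

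### Broader context

The coloring model is the square-lattice counterpart of Baxter's three-coloring model [Bax]. Its height function and loop reversals were studied by Kondev and Henley [KH]. Jacobsen and Kondev [JK] predicted that the loop model is noncritical for $n>2$. The Bethe equations go back to Nienhuis [Nie], and Jacobsen and Zinn-Justin [JZ] identified the underlying $U_q(\widehat{\mathfrak{sl}}_4)$ structure.

Edge colorings are also labelings of an $\mathfrak{sl}_4$ web. Robert [Rob] weights such labelings by the orientations of their two-colored cycles. Up to orientation conventions, our strands are the simple strands and the $(1,4)$-strands of Russell and Tymoczko [RT], and our boundary condition is their base stranding. Distributing a loop weight over the turns of the loop is the method of Baxter, Kelland and Wu [BKW].

For the antiferroelectric six-vertex model, the Bethe ansatz was made rigorous in [DGHMT], and Baxter's formulas for its ordered phase are treated in the recent preprint [BF]. Ray and Spinka [RS] used the drift of a height function along biased loops to prove discontinuity of the random-cluster transition. Lemma 7 uses the same drift for four families at once. The theta-function law in Theorem 13 has the form predicted by corner transfer matrix methods [JM].

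## 2. Preliminaries

Throughout, $n=q+q^{-1}$ with $q=e^\lambda\ge1$, and $t=q^{-2}$. Colors and coordinate indices lie in $\mathbb Z/4$. Constants may depend on $\lambda$.

### 2.1. Double loop configurations

**Definition 1.** A *double loop configuration* colors each edge black or grey, with two edges of each kind at every vertex. On the $L\times L$ torus with $L$ even, set
$$Z_L(n)=\sum_\omega n^{\#\{\text{black and grey loops of }\omega\}}.$$
A measure on configurations of the plane, all of whose loops are almost surely finite, is *Gibbs* if the following holds. Given the configuration outside a finite edge set, the conditional law is proportional to $n$ raised to the number of loops meeting that set.

Each loop has two alternating colorings, so $Z_L(2)$ is the number of proper four-edge-colorings of the torus.

### 2.2. Heights and strands

Index the faces of the lattice by $\mathbb Z^2$. Give a face $x$ the *class* $\mathrm{cl}(x)=1,2,3,4$ according as $x\equiv(0,0),(1,0),(1,1),(0,1)$ modulo $2$. Direct each dual edge from class $c-1$ to class $c$. The four dual edges around any vertex then form a directed cycle.

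Let $\delta_1,\dots,\delta_4$ be the standard basis of $\mathbb Z^4$, and put
$$P=\Big\{\nu\in\mathbb Z^4:\sum_i\nu_i=1\Big\},\qquad \varepsilon_c=\delta_c-\delta_{c-1},\qquad \alpha_i=\varepsilon_i-\varepsilon_{i+1},\qquad \mathrm{cl}(\nu)=\sum_i i\nu_i \bmod 4 .$$

**Definition 2.** A *height function* is a class-preserving map $h:\mathbb Z^2\to P$ such that, for each dual edge $x\to y$, we have $h(y)-h(x)=\varepsilon_c$ for some $c$. We give the edge between $x$ and $y$ the color $c$.

Four of the vectors $\varepsilon_c$ sum to zero exactly when they are distinct. So height functions up to an additive constant are the same as proper colorings.

**Definition 3.** An *$i$-strand* is a component of the set of edges colored $i$ or $i+1$. The coordinate $h_i$ changes by $\pm1$ across these edges and is constant across the others. We direct each $i$-strand so that the larger value of $h_i$ is on its left. A closed strand has *sign* $+1$ if it is counterclockwise and $-1$ otherwise.

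To *reverse* a strand is to exchange its two colors. Reversing a closed $i$-strand of sign $s$ subtracts $s\alpha_i$ from $h$ on its interior.

**Example 4.** The *base height function* is $h^0(x)=\delta_{\mathrm{cl}(x)}$. Its $i$-strands are the positive unit squares around the faces of class $i$.

We use the coordinates and quadratic form
$$X=\nu_2-\nu_4,\quad Y=\nu_1-\nu_3,\quad V=\nu_1-\nu_2+\nu_3-\nu_4,\qquad Q(\nu)=X^2+Y^2+\tfrac14V^2 .$$
The reflections $s_i\nu=\nu-\nu_i\alpha_i$ preserve class. Direct substitution gives, for all $\nu\in\mathbb Z^4$,
$$Q(s_i\nu)=Q(\nu)+2\nu_i\sum_j\nu_j. \tag{2}$$

An *ice function* is a map $\mathbb Z^2\to\mathbb Z$ that changes by $\pm1$ across every edge. For example, $d_i=h_{i+1}-h_{i-1}$ increases along the dual edges of colors $i,i+1$ and decreases along the others. Thus $d_i$ records the undirected strands of types $i$ and $i+2$. In particular, $d_1=X$ records the double loop configuration.

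### 2.3. Turning

Let $\rho_i(v)$ be $1$, $0$ or $-1$ according as the $i$-strand through the vertex $v$ turns left, goes straight or turns right.

**Lemma 5.** *At every vertex $v$,*
$$\rho_1+\rho_3=\rho_2+\rho_4=\tfrac12\sum\,(Y\,\Delta X-X\,\Delta Y).$$
*The sum is over the four dual edges around $v$, with $X$ and $Y$ evaluated at the tail. We call this common value $\tau(v)$.*

*Proof.* Read the colors along the directed cycle around $v$. Then $\rho_i=1$ if $i+1$ immediately follows $i$, $\rho_i=-1$ if it immediately precedes $i$, and $\rho_i=0$ otherwise. Both sums of turns are therefore $2$ for the cyclic order $1234$, $-2$ for $1432$, and $0$ for the other four orders.

The steps $(\Delta Y,\Delta X)$ for colors $1,2,3,4$ are $(1,1),(-1,1),(-1,-1),(1,-1)$. The last expression is the signed area enclosed by these steps, which takes the same values. ∎

For a finite vertex set $R$ we use the weight $q^{T_R}$, where $T_R=\frac14\sum_{v\in R}\tau(v)$. The turns of a closed strand sum to four times its sign. Hence reversing a closed strand of sign $s$ inside $R$ multiplies the weight by $q^{-2s}$, *whatever the type of the strand*.

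## 3. Strands in finite volume

### 3.1. The base boundary condition

Let $\Lambda$ be a rectangle of faces and $R(\Lambda)$ the set of their vertices. Let $\mu_\Lambda$ be the probability measure proportional to $q^{T_{R(\Lambda)}}$ on height functions equal to $h^0$ outside $\Lambda$. Write $Z^0_\Lambda$ for its partition function. All strands of such a function are closed. Call a strand *pinned* if it contains an edge between two faces outside $\Lambda$.

**Lemma 6.** *Fix $i$.*

1. *Every ice function equal to $d_i^0$ outside $\Lambda$ occurs as $d_i$.*
2. *Given $d_i$, the pinned strands of types $i$ and $i+2$ are positive. The other strands of these types have independent signs, each positive with probability $q/n$.*
3. *The total weight of $d_i$ is $c_\Lambda\, q^{\#\mathrm{pinned}}n^{\#\mathrm{unpinned}}$. Here we count strands of types $i$ and $i+2$ meeting $R(\Lambda)$, and $c_\Lambda=e^{O(|\partial\Lambda|)}$ does not depend on $d_i$.*
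4. *The value $h_i(x)$ is the sum of the signs of the $i$-strands surrounding $x$, and at most one of these is pinned.*

*Proof.* Such an ice function defines two families of finite loops, and every choice of signs gives a proper coloring. The coloring satisfies the boundary condition exactly when each edge between two faces outside $\Lambda$ has its base color.

Suppose one of these edges lies on an $i$-strand. It separates a face of class $i$ from a face $y$ of another class. A horizontal or vertical ray of faces from $y$ avoids both $\Lambda$ and class $i$, so $y$ lies outside every $i$-strand. The edge therefore has its base color exactly when the strand is positive. The same holds for type $i+2$. Together with Lemma 5, this gives 1–3.

The same ray shows that no $i$-strand surrounds a pinned $i$-strand. Since $h_i(y)=0$, statement 4 follows. ∎

### 3.2. A Gaussian bound

Let $N_i(x)$ be the number of closed $i$-strands surrounding $x$.

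**Lemma 7.** *For $\lambda>0$, every $\Lambda$, every face $x$ and every $\nu\in P$,*
$$\sum_i\mu_\Lambda[N_i(x)]\le\coth\lambda,\qquad \mu_\Lambda(h(x)=\nu)\le q^{5/4-Q(\nu)}.$$

*Proof.* Lemma 6 gives $\mu_\Lambda[h_i(x)]\ge\tanh\lambda\cdot\mu_\Lambda[N_i(x)]$. The left sides sum to $1$, which proves the first bound.

For the second, suppose $\nu_i=-m<0$. Condition on $d_i$ and on the signs of the $(i+2)$-strands. Then $h(x)$ is confined to a coset of $\mathbb Z\alpha_i$, which contains both or neither of $\nu$ and $s_i\nu$. Moreover $h_i(x)=o+S$, where $o\in\{0,1\}$ is fixed and, for some $N$,
$$\Pr(S=s)=\binom N{(N+s)/2}q^sn^{-N}.$$
Since $|m-o|\le m+o$, we have $\Pr(S=-m-o)\le q^{-2m}\Pr(S=m-o)$.

By (2), replacing $\nu$ by $s_i\nu$ therefore does not decrease $q^{Q(\nu)}\mu_\Lambda(h(x)=\nu)$, and it lowers $Q$ by $2m$. After finitely many such steps no coordinate is negative. Then $\nu$ is some $\delta_c$, and $Q(\delta_c)=5/4$. ∎

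### 3.3. Other boundary conditions

We need the following interpolation. Let $A$ and $B$ be ice functions of the same parity, with $A$ defined at least on a rectangle containing a set $S$. Put
$$U^-(x)=\max_{y\in S}\big(A(y)-|x-y|_1\big),\qquad U^+(x)=\min_{y\in S}\big(A(y)+|x-y|_1\big).$$
Then
$$\max\big(U^-,\min(B,U^+)\big) \tag{3}$$
is an ice function. It equals $A$ on $S$, and it equals $B$ at every $x$ with $\mathrm{dist}(x,S)\ge|B(x)|+\max_S|A|$.

For a rectangle $R$ of vertices, let $Z_R^{\rm free}$ be the sum of $q^{T_R}$ over the proper colorings of the edges meeting $R$. It is submultiplicative under cutting rectangles. Hence
$$f(\lambda)=\lim |R|^{-1}\log Z_R^{\rm free}$$
exists as both sides of $R$ tend to infinity. The function $f$ is convex and Lipschitz on $[0,\infty)$.

**Lemma 8.** *For $\lambda\ge0$, both $|\Lambda|^{-1}\log Z^0_\Lambda$ and $L^{-2}\log Z_L(n)$ converge to $f(\lambda)$.*

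*Proof.* We ignore factors $e^{O(|\partial R|)}$. A coloring of $R$ has $O(|\partial R|)$ open strands. Each is a simple arc joining boundary points of a rectangle, so it has bounded total turning. Thus $Z_R^{\rm free}$ is comparable to the sum of $n^{\#\text{closed loops}}$ over the black and grey patterns on $R$. This bounds $Z_L(n)$ from above by $Z_R^{\rm free}$. Clearly also $Z_\Lambda^0\le Z^{\rm free}_{R(\Lambda)}$.

Conversely, take a coloring of $R$. Reverse some open strands of types $2$ and $4$ so that, for each type, incoming and outgoing ends alternate along the boundary. This is possible because strands of one type do not cross. The operation is $e^{O(|\partial R|)}$-to-one and changes $T_R$ by $O(|\partial R|)$.

Now $h_2$ and $h_4$ each take at most two consecutive values on the ring of faces around $R$. After adding an even constant, $|X|\le2$ on this ring. By (3), $X$ extends outward to an ice function equal to $X^0$ at distance $3$ and beyond.

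Lemma 6 then bounds $Z_R^{\rm free}$ by $Z_\Lambda^0$, for a rectangle $\Lambda$ exceeding $R$ by a bounded margin. Placing $\Lambda$ in a slightly larger even torus bounds $Z^0_\Lambda$ by $Z_L(n)$. ∎

## 4. Strands in infinite volume

Fix $\lambda>0$. Pinned strands are the only reason that the reflection step in Lemma 7 is an inequality. We now pass to a limit in which they disappear.

### 4.1. A limit measure

**Lemma 9.** *There is a $(2\mathbb Z)^2$-invariant measure $\mu$ on height functions with the following properties.*

1. *It is a weak limit of mixtures of measures $\mu_\Lambda$ with $\Lambda$ symmetric about the horizontal axis. In these mixtures, any fixed box lies in $\Lambda$ with probability tending to one.*
2. *It satisfies the bounds of Lemma 7 and the DLR equations for the weight $q^T$.*
3. *For the law of each $d_i$, replacing one pattern in a box by another with the same boundary values preserves null sets.*
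4. *If $f$ is differentiable at $\lambda$, then $f'(\lambda)=\bar\tau/4$. Here $\bar\tau$ is the $\mu$-mean of $\tau$, averaged over a period.*

*Proof.* Let $\Lambda_{M,N}=\{|x_1|<2M,\ |x_2|<2N\}$. Reflection in a row of faces preserves classes, the directions of dual edges, and $\tau$. So if $A$ is the transfer matrix from an even row of heights to the next row, the two-row transfer matrix is $AA^{\mathsf T}$.

This finite matrix is positive semidefinite and does not annihilate the base row. Its powers applied to the base row therefore converge after normalization. Hence, for fixed $M$, the law of a block of rows starting at an even level converges as its distances to the top and bottom tend to infinity.

Consider the average of the translates of $\mu_{\Lambda_{M,N}}$ by $(2j,0)$ with $|j|<M$. Consider also the average of its translates by $(2j,2k)$ with $|j|<M$ and $|k|<N$. These two averages have the same limit as $N\to\infty$. Let $\mu$ be a subsequential limit of that limit as $M\to\infty$, which exists by Lemma 7. Then $\mu$ is invariant, and 1 and 2 follow.

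By Lemma 6, a replacement as in 3 changes finite-volume probabilities by a bounded factor. This bound passes to the limit. Statement 4 follows from Lemma 8 and convergence of the derivatives of convex functions. ∎

### 4.2. Counting infinite strands

Fix a type $i$. Let $B_R=[-R,R]^2\cap\mathbb Z^2$. Let $k_R$ be the number of infinite $i$-strands containing an edge between two faces of $B_R$.

**Lemma 10.** *There is a constant $C$ such that $\mu(k_R\le C\sqrt{\log R})\to1$.*

*Proof.* Delete the dual edges crossed by infinite $i$-strands, and call the remaining clusters of faces *regions*. The regions are the vertices of a tree whose edges are the infinite strands.

A region bordered by three infinite strands has at least three ends. Indeed, the six tails cut the exterior of a large box into six sectors, and the region runs along each tail, so it reaches infinity in at least three sectors. By the Burton–Keane counting argument, a periodic bond percolation on $\mathbb Z^2$ almost surely has no cluster with three or more ends [BK; LP, Chapter 7]. So the tree is almost surely a path.

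By Lemma 7, with probability tending to one we have $|d_i|\le m$ on $B_R$, where $m=\lceil C'\sqrt{\log R}\,\rceil$. On this event, use (3) inside $B_R$ to make $d_i$ equal to $d_i^0$ on $B_{R-m-1}$. The values on the boundary of $B_R$ are unchanged. By Lemma 9(3), the new tree is almost surely still a path.

The number $k_R$ is also unchanged. This is because deleting the edges between faces of $B_R$ from the $i$-strands leaves exactly $2k_R$ one-way infinite paths.

In the new configuration, any two faces of $B_R$ are joined by a path crossing at most $4m+6$ edges of $i$-strands. To find it, walk to the inner box and then travel through faces not of class $i$. The regions meeting $B_R$ form a path with $k_R$ edges, so $k_R\le4m+6$. ∎

### 4.3. Connection probabilities

Let $e_j$ be the edge between the faces $(j,0)$ and $(j+1,0)$. Let $A_K(j,j')$ be the event that $e_j$ and $e_{j'}$ lie on the same $i$-strand and that $|h_i|\le K$ on the faces adjacent to them.

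The next bound is in the spirit of arguments that exclude off-diagonal order in one-dimensional quantum systems with small density fluctuations [PS].

**Lemma 11.** *For $r=j'-j\ge2$, we have $\mu(A_K(j,j'))\le C_K/\log r$.*

*Proof.* It suffices to bound, uniformly in a box $B$, the probability of the subevent $A$ on which the connection occurs inside $B$. We first work with $\mu_\Lambda$, where $\Lambda$ is symmetric about the axis and contains a neighborhood of $B$.

*Cutting the strand.* On $A$, choose an arc $\gamma\subset B$ of the strand from the midpoint $u$ of $e_j$ to the midpoint $u'$ of $e_{j'}$. Exchange the colors $i$ and $i+1$ along $\gamma$, including its two terminal half-edges.

The result is a proper coloring of each half-plane. Let $h^+$ and $h^-$ be the upper and lower height functions, both equal to $h^0$ outside $\Lambda$. Their increments along the axis differ only at $e_j$ and $e_{j'}$. So if $\xi$ is the row of $h^+$ on the axis, the row of $h^-$ is one of
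$$\xi^\pm=\xi\pm\alpha_i\mathbf 1_{(j,j']}.$$
Each pair $(h^+,h^-)$ arises at most twice, since $\gamma$ is determined by whether it leaves $u$ upward or downward.

*The change of weight.* The operation multiplies the weight by $q^{-2W}$, where $W=\frac14\sum_{v\in\gamma}\rho_i(v)$. By Hopf's secant argument [Hop], the total turning of a simple arc is the sum of its changes of argument about its two endpoints.

Up to an error of $1$, the quantity $|W|$ is therefore bounded by the sum of the absolute values of two signed crossing numbers. The first counts crossings of $\gamma$ with the axis to the left of $u$, and the second counts those to the right of $u'$. At each crossing the operation negates an increment of $h_i$. So these numbers are, up to sign,
$$\tfrac12\big(h_i(j,0)-\xi_i(j)\big)\quad\text{and}\quad\tfrac12\big(h_i(j'+1,0)-\xi_i(j'+1)\big).$$
The old weight is thus at most $q^{2+2K}G(\xi)$ times the new one, where
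$$G(\xi)=q^{|\xi_i(j)|+|\xi_i(j'+1)|}=G(\xi^\pm).$$

By symmetry, the two half-planes have the same partition function $\psi(\xi)$. The row on the axis has law $\pi(\xi)=\psi(\xi)^2/Z_\Lambda^0$. Summing over $(h^+,h^-)$ gives
$$\mu_\Lambda(A)\le2q^{2+2K}\sum_\pm\sum_\xi G(\xi)\sqrt{\pi(\xi)\pi(\xi^\pm)}. \tag{4}$$

*Detecting the jump.* Put
$$H_j(\xi)=\sum_{m=1}^r\frac{\xi_i(j+m)-\xi_i(j-m)}m .$$
Then $|H_j(\xi^\pm)-H_j(\xi)|\ge2\log r$. So in each term of (4), at least one of the two rows has $|H_j|\ge\log r$. Lemma 7 bounds $\mu_\Lambda[G^2]$ uniformly, and Cauchy–Schwarz gives
$$\mu_\Lambda(A)\le C_K\,\mu_\Lambda(|H_j|\ge\log r)^{1/2}.$$
By Jensen's inequality and Lemma 9(1), the same bound holds for $\mu$.

The sums $\sum_{m\le r}\sin(m\theta)/m$ are bounded uniformly in $r$ and $\theta$. Parseval's identity therefore gives
$$\sum_{|j|\le J}H_j^2\le C\sum_{|j|\le J+r}h_i(j,0)^2.$$
Take expectations, divide by $J$, and let $J\to\infty$. By periodicity, $\mu[H_j^2]\le C'$ uniformly in $j$ and $r$. Chebyshev's inequality completes the proof. ∎

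**Theorem 12.** *Under $\mu$, almost surely every strand is finite.*

*Proof.* Suppose first that, with positive probability, some fixed edge lies on an infinite $i$-strand that crosses no even row of faces. Such strands through different vertical $2\mathbb Z$-translates of this edge are distinct. So $k_R\ge cR$ with probability bounded below, contrary to Lemma 10.

Hence, if infinite $i$-strands exist with positive probability, some $e_j$ lies on one with positive probability. Let $S_R$ count the $j\in[0,R)$ such that $e_j$ lies on an infinite $i$-strand and $|h_i|\le K$ on both sides of $e_j$. For large $K$ there is $c>0$ with $\mu(S_R\ge cR)\ge c$ for all large $R$.

At least $S_R^2/k_R$ ordered pairs of these edges lie on a common strand. By Lemma 10, the expected number of such pairs is at least $c'R^2/\sqrt{\log R}$. By Lemma 11, it is $O(R^2/\log R)$. This is a contradiction. ∎

### 4.4. The reflection identities

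By Theorem 12 and Lemma 9(2), the integer
$$a_i=h_i(x)-\sum_{i\text{-strands }\ell\text{ around }x}\mathrm{sign}(\ell)$$
is almost surely defined and does not depend on $x$.

A finite modification of $h$ alters only finitely many strands, all of them finite. Taking $x$ far away shows that $a=(a_1,\dots,a_4)$ is unchanged. So, for each value $a$ of positive probability, the conditional measure $\mu_a=\mu(\,\cdot\mid a)$ is $(2\mathbb Z)^2$-invariant and satisfies the DLR equations. Put $\hat h=h-a$.

**Theorem 13.** *Let $\mathcal A$ be an event invariant under reversing the $i$-strands around $x$. Then*
$$\mu_a(\hat h(x)=s_i\nu,\ \mathcal A)=t^{\nu_i}\,\mu_a(\hat h(x)=\nu,\ \mathcal A). \tag{5}$$
*Moreover $\hat h(x)\in P$. Its law is proportional to $q^{-Q(\nu)}$ on the elements of $P$ of class $\mathrm{cl}(x)-\mathrm{cl}(a)$.*

*Proof.* Reversing all $i$-strands around $x$ is an involution that modifies finitely many heights. It sends $\hat h(x)$ to $s_i\hat h(x)$ and multiplies the weight by $q^{-2\hat h_i(x)}$. The DLR equations give (5). Reversing one strand at a time gives, in the same way,
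$$\mu_a[\hat h_i(x)]=\tanh\lambda\cdot\mu_a[N_i(x)]. \tag{6}$$

Let $k=1-\sum_ia_i=\sum_i\hat h_i(x)$. Some face is surrounded by a strand with positive probability, so (6) gives $k\ge1$. By (2) and (5), the quantity
$$q^{Q(\nu)/k}\mu_a(\hat h(x)=\nu)$$
is invariant under all four reflections.

The form $Q$ is unbounded on each orbit, because reflecting in a positive coordinate increases it by at least $2$. On the other hand, Lemma 7 gives $\mu_a(\hat h(x)=\nu)\le Cq^{-Q(\nu+a)}$. This forces $k=1$.

Finally, the proof of Lemma 7 shows that every element of $P$ of class $c$ lies in the orbit of $\delta_c$. ∎

## 5. Applications of the reflection identities

From now on, $p=t^4$ and $(x)_\infty=\prod_{j\ge0}(1-xp^j)$.

### 5.1. Plaquette order

Let $N_b(x)$ and $N_g(x)$ count the black and grey loops surrounding the face $x$.

**Theorem 14.** *For $n>2$, the $\mathrm{FPL}^2$ model has a $(2\mathbb Z)^2$-invariant Gibbs measure in which all loops are finite, $N_b(x)$ and $N_g(x)$ have finite means, and*
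$$\mathbb E[N_b(x)-N_g(x)]=\frac{(-1)^{x_1}+(-1)^{x_2}}2\,\coth\lambda\prod_{m\ge1}\tanh(m\lambda)\tanh(2m\lambda).$$
*In particular, its four translates are distinct Gibbs measures.*

*Proof.* Take the black and grey loops under some $\mu_a$. Suppose two configurations differ on a finite edge set. The loops through the endpoints of this set cover the same finite set of edges in both. Summing $q^T$ over the signs of those loops gives a factor $n$ for each. So the DLR equations for heights imply the Gibbs property.

Translate the loop configuration so that $\hat h$ has class $1$ at the origin. By (6), the expectation in the theorem is $\coth\lambda$ times the mean of $Y(\hat h(x))$.

Exchanging $\nu_1$ and $\nu_3$ preserves $Q$ and negates both $Y$ and the class. It therefore suffices to treat class $1$. This class consists of the points
$$(Y,X,V)=(1+2u,\ 2v,\ 1+4w),\qquad u+v+w\text{ even}.$$

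Insert the indicator $\frac12(1+(-1)^{u+v+w})$ into the sums. Both $\sum_uYq^{-Y^2}$ and $\sum_u(-1)^uq^{-Y^2}$ vanish, so the mean of $Y$ is
$$\frac{\sum(-1)^u(2u+1)t^{2u(u+1)}}{\sum t^{2u(u+1)}}\cdot\frac{\sum(-1)^vt^{2v^2}}{\sum t^{2v^2}}\cdot\frac{\sum(-1)^wt^{2w^2+w}}{\sum t^{2w^2+w}},$$
with all sums over $\mathbb Z$. By the Jacobi triple product and its derivative [HW, Chapter XIX], this equals
$$\frac{(p)_\infty^2}{(-p)_\infty^2}\cdot\frac{(t^2)^2_\infty}{(-t^2)^2_\infty}\cdot\frac{(t)_\infty(t^3)_\infty}{(-t)_\infty(-t^3)_\infty}.$$
Now use $(1-t^m)/(1+t^m)=\tanh(m\lambda)$. ∎

### 5.2. An equation for one edge

Sample $\hat h$ under $\mu$. Choose a vertex uniformly from a period, and choose one of its four dual edges uniformly. Let $\nu$ be the value of $\hat h$ at the tail of this edge, and let $c$ be its color. Finally, shift the coordinate indices of $\nu$ and the color $c$ by a common uniform element of $\mathbb Z/4$. Define
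$$\Phi(r)=\frac{\mathbb E[r^{-X(\nu)}\mathbf 1_{c=3}]}{\mathbb E[r^{-X(\nu)}]}.$$

**Lemma 15.** *The function $\Phi$ is meromorphic on $\mathbb C^*$, with poles only on $-t^{2\mathbb Z}$, each of order at most two. It satisfies $\Phi(1)=\frac14$ and*
$$(1-t^3r^2)\,\Phi(t^2r)=(1-tr^2)\,\Phi(r)+\frac{(1-t)r}{1+r}. \tag{7}$$
*Moreover $\bar\tau=-16\Phi'(1)-2$.*

*Proof.* For $z\in(\mathbb C^*)^4$, put $E_j(z)=\mathbb E[z^\nu\mathbf 1_{c=j}]$ and $u_j=z_j/z_{j-1}$. By Theorem 13, the $E_j$ are holomorphic and homogeneous of degree one. The heights at the tail and the head have the same law, so
$$\Theta:=\sum_jE_j=\sum_ju_jE_j. \tag{8}$$

Let $\sigma_i$ replace $z_i$ by $tz_{i-1}z_{i+1}/z_i$. Then $(\sigma_iz)^\nu=t^{\nu_i}z^{s_i\nu}$, and $\sigma_i$ sends $(u_i,u_{i+1})$ to $(tu_{i+1},u_i/t)$.

Applying (5) at the tail shows that $\sigma_i$ preserves $E_i+E_{i+1}$ and each of the other two $E_j$. Applying it at the head shows that $\sigma_i$ preserves $u_iE_i+u_{i+1}E_{i+1}$. Solving these two linear equations, with $y=u_{i+1}/u_i$, gives
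$$(1-t^2y)E_i(\sigma_iz)=(1-t)E_i(z)+(1-ty)E_{i+1}(z). \tag{9}$$

Now take $z=(1,r^{-1},1,r)$, so that $z^\nu=r^{-X}$. Write $E_j(r)$ and $\Theta(r)$ for the values at this point. Here $u=(r^{-1},r^{-1},r,r)$, and (8) gives
$$E_3+E_4=\frac{\Theta}{1+r},\qquad E_1+E_2=\frac{r\,\Theta}{1+r}. \tag{10}$$

Applying $\sigma_2,\sigma_1,\sigma_3,\sigma_2$ in this order takes $z$ to
$$z'=t^2r^2\,\big(1,\ t^2r,\ 1,\ (t^2r)^{-1}\big).$$
By homogeneity and the shift of indices by two,
$$E_1(z')=t^2r^2E_3(t^2r),\qquad\Theta(r)=\Theta(z')=t^2r^2\,\Theta(t^2r).$$
The last two reflections do not change $E_1$. Using (9) with $y=r^2$ and then with $y=tr^2$, we obtain
$$(1-t^3r^2)E_1(z')=(1-t)\big(E_1(r)+E_2(r)\big)+(1-tr^2)E_3(r).$$
Dividing by $\Theta(r)$ and using (10) proves (7).

By the argument principle, $\Theta$ has two zeros modulo $t^{2\mathbb Z}$. It vanishes at $-1$ by (10). This zero is double, since the shift of indices by two gives $\Theta(1/r)=\Theta(r)$. This proves the claim about poles. It also gives $\Theta'(1)=0$, and clearly $\Phi(1)=\frac14$.

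Finally, $Y\Delta X-X\Delta Y$ is invariant under shifts of indices, and it equals $X-Y$ for color $3$. So Lemma 5 gives
$$\bar\tau=8\,\mathbb E[(X-Y)\mathbf 1_{c=3}].$$
Shifting indices by one gives $\mathbb E[Y\mathbf 1_{c=3}]=\mathbb E[X\mathbf 1_{c=4}]$. Differentiating (10) at $r=1$ gives $\mathbb E[X\mathbf 1_{c\in\{3,4\}}]=\frac14$. Since $\mathbb E[X\mathbf 1_{c=3}]=-\Phi'(1)$, the last assertion follows. ∎

For $c\in\{0,1,2,3\}$, put
$$M_c=\sum_{m\ge1,\ m\equiv c\ (4)}\frac{m\,t^m}{1-t^m}.$$

**Lemma 16.** *We have $\Phi'(1)=-\frac14+\frac12(M_0+M_1-M_2-M_3)$.*

*Proof.* See Appendix A. ∎

### 5.3. The free energy

**Theorem 17.** *For $n=2\cosh\lambda>2$, the limit of $L^{-2}\log Z_L(n)$ along even $L$ is given by (1). Equivalently, it is*
$$\frac\lambda2+\sum_{m\ge1}\frac{e^{-m\lambda}\sinh m\lambda}{m\cosh2m\lambda}.$$

*Proof.* By Lemma 8, the limit is $f(\lambda)$. By Lemmas 9(4), 15 and 16, at every point of differentiability
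$$f'(\lambda)=\tfrac12-2(M_0+M_1-M_2-M_3).$$
This is the derivative of the right side of (1). Since $f$ is Lipschitz, the two sides of (1) differ by a constant.

A coloring of a rectangle is determined by the color of one edge and the cyclic orders at all vertices. Together with the base coloring, this gives
$$\lambda/2\le f(\lambda)\le\log\big(q^{1/2}+4+q^{-1/2}\big).$$
Letting $\lambda\to\infty$ shows that the constant is zero. Expanding the logarithms in (1) gives the series. ∎

**Corollary 18.** *Let $C_L$ be the number of proper four-edge-colorings of the $L\times L$ grid graph, or of the $L\times L$ torus with $L$ even. Then*
$$\lim_{L\to\infty}C_L^{1/L^2}=\frac{\Gamma(1/4)^2}{\sqrt{2\pi^3}}.$$

*Proof.* A coloring of the grid extends to the edges leaving it in $2^4$ ways. By this and Lemma 8, the limit is $e^{f(0)}$ in both cases.

Put $\Gamma_p(x)=(1-p)^{1-x}(p)_\infty/(p^x)_\infty$. The product in (1) equals
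$$\frac{\Gamma_p(1/4)\,\Gamma_p(1)}{\Gamma_p(1/2)\,\Gamma_p(3/4)}.$$
As $p\to1$ we have $\Gamma_p\to\Gamma$ [GR, §1.10]. The result follows from the continuity of $f$ and the identity $\Gamma(1/4)\Gamma(3/4)=\pi\sqrt2$. ∎

## 6. Open Questions

We close with three questions that our arguments do not answer.

1. The *correlation length* question: do loop lengths have exponential tails in the measures of Theorem 14, as predicted in [JK, JZ]?
2. The *critical line* question: can strand reversal establish the formula of [DN] for $0\le n<2$, where the vertex weights are complex?
3. The *unequal weights* question: does plaquette order persist when the black and grey weights are different and both exceed $2$? Lemma 5 supplies all four reflections only when the weights agree.

## Appendix A. Solving the difference equation

We prove Lemma 16. Put
$$g(x)=\frac x{1-x},\qquad D=x\frac d{dx},\qquad G=Dg=g+g^2,\qquad G_c=\sum_{m\ge1,\ m\equiv c\ (4)}G(t^m).$$
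Write $[F]_1$ for the coefficient of $\log x$ in the Laurent expansion of $F$ in powers of $\log x$ at $x=1$.

For $b=tp^j$ with $j\ge0$, define
$$\eta_b(x)=\frac{(bx)_\infty(p/b)_\infty}{(b)_\infty(px/b)_\infty},\qquad \phi_b(x)=x^{2j+1/2}\,\eta_b(x)\,\frac{1-b}{x-b},\qquad S_b(x)=\sum_{k\ge1}\frac{\phi_b(p^kx)}{p^kx-1}.$$
Then $\phi_b(1)=1$, and
$$\frac{\phi_b(px)}{\phi_b(x)}=\frac{b(b-x)}{1-bx},\qquad \frac{\phi_{bp}(x)}{\phi_b(x)}=\frac{x^2(1-b)(1-bp)}{(1-bx)(x-bp)}. \tag{11}$$

Let $\eta=\eta_t$. We have $D^2\log\eta(1)=G_3-G_1$, and we put
$$\kappa=D\eta(1)=\sum_{j\ge0}\big(g(t^{4j+3})-g(t^{4j+1})\big),\qquad F(x)=\frac{(1-t)\,x\,\eta(x)}{(1-tx)(1-x)}.$$

### A.1. Reduction to a series

Set $x=r^2$ and $x^{1/2}=r$. Define
$$U(r)=\eta(x)\Big(\Phi(r)+\frac r{1-x}\Big).$$
Since $\eta(px)=\eta(x)(1-t^3x)/(1-tx)$, equation (7) becomes
$$U(r)-U(t^2r)=F(x)+\frac{\phi_t(px)}{px-1}.$$
Hence
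$$\mathcal E(r)=U(r)-\sum_{k\ge0}F(p^kx)-S_t(x)$$
is invariant under $r\mapsto t^2r$.

In $0<|r|<1$, the only poles of $\mathcal E$ are those of $\Phi$. So $\mathcal E$ is an elliptic function with at most a double pole at $r=-1$ and no other pole. The difference $\mathcal E(r)-\mathcal E(1/r)$ then has at most one simple pole, so it is constant. Therefore $\mathcal E'(1)=0$, and
$$\frac{\Phi'(1)}2+\frac\kappa4=\Big[\sum_{k\ge0}F(p^kx)\Big]_1+DS_t(1)+\Big[\frac{x^{1/2}\eta(x)}{x-1}\Big]_1. \tag{12}$$

Using $(e^\ell-1)^{-1}=\ell^{-1}-\frac12+\frac\ell{12}+\cdots$, the last term is
$$\frac1{12}-\frac18+\frac{\kappa^2+G_3-G_1}2. \tag{13}$$

### A.2. The bilateral sum

The function $\chi(x)=x^{1/2}\eta(1/x)/\eta(x)$ satisfies
$$\chi(px)=\chi(x),\qquad\chi(1)=1,\qquad D\chi(1)=\tfrac12-2\kappa.$$
Also $F(1/x)=\chi(x)\phi_t(x)/(x-1)$. Therefore
$$B(x):=\sum_{k\in\mathbb Z}F(p^kx)=\sum_{k\ge0}F(p^kx)+\chi(1/x)S_t(1/x).$$

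The function $B$ is invariant under $x\mapsto px$. It has at most simple poles, lying on $p^{\mathbb Z}$ and $tp^{\mathbb Z}$, and its principal part at $x=1$ is that of $g$. So
$$B(x)-\sum_{k\in\mathbb Z}\big(g(p^kx)-g(p^kx/t)\big)$$
is elliptic with at most one simple pole, and hence constant.

Since $G(1/x)=G(x)$, we get $[B]_1=-\frac1{12}+2G_0-G_1-G_3$. Substituting this and (13) into (12) gives
$$\frac{\Phi'(1)}2=2G_0-\frac{3G_1+G_3}2+\frac{(1-4\kappa)^2-5}{32}+\Sigma, \tag{14}$$
where
$$\Sigma=2DS_t(1)+\big(\tfrac12-2\kappa\big)S_t(1).$$

### A.3. Telescoping

We evaluate $\Sigma$ by the method of Wilf and Zeilberger [WZ]. Put
$$C_b(x)=g(bx)-g(b^2)-g(b^2p)\,\frac{(1-b)x}{1-bx}.$$
Clearing denominators verifies
$$C_b(x)-\frac{b(b-x)}{1-bx}\,C_b(px)=\frac1{px-1}\left(\frac{b(b-x)}{1-bx}+\frac{bp\,x^2(1-b)(1-bp)}{(1-bx)(1-bpx)}\right).$$
By (11), this says
$$\phi_b(x)C_b(x)-\phi_b(px)C_b(px)=\frac{\phi_b(px)-\phi_{bp}(px)}{px-1}.$$
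Summing over $x,px,p^2x,\dots$ gives $S_b-S_{bp}=\phi_bC_b$.

For $x$ in a small complex neighborhood of $1$, (11) gives $\phi_{tp^j}(x)=O(|x|^j)$, and then $S_{tp^j}(x)=O(|px|^j)$. Hence
$$S_t=\sum_{j\ge0}\phi_{tp^j}C_{tp^j}$$
uniformly near $1$, and we may differentiate term by term.

For $b=tp^j$, induction using (11) gives $D\phi_b(1)=\kappa+j-\frac12-g(b)$. Also
$$C_b(1)=g(b)-g(b^2)-g(b^2p),\qquad DC_b(1)=G(b)-g(b^2p)\big(1+g(b)\big).$$
Using $2g(b)g(b^2)=g(b)^2-g(b^2)$, the $j$th term of $\Sigma$ simplifies to
$$\big(2j+\tfrac12\big)\big(g(t^{4j+1})-g(t^{8j+2})\big)-\big(2j+\tfrac32\big)g(t^{8j+6})+G(t^{4j+1}).$$
Therefore
$$\Sigma=\tfrac12M_1-\tfrac14M_2+G_1.$$

### A.4. Conclusion

By Jacobi's two-square and four-square theorems [HW, Chapters XVII and XX],
$$(1-4\kappa)^2=\Big(\sum_{m\in\mathbb Z}t^{m^2}\Big)^4=1+8(M_1+M_2+M_3).$$
Apply the identity $\sum_{k\ge1}G(x^k)=\sum_{m\ge1}m\,g(x^m)$ at $x=t,t^2,t^4$. This gives
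$$G_0=\tfrac14M_0,\qquad G_1+G_3=M_1+M_3+\tfrac12(M_0+M_2).$$
Substituting into (14),
$$\tfrac12\Phi'(1)=-\tfrac18+\tfrac14(M_0+M_1-M_2-M_3).$$
This proves Lemma 16. ∎
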